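\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\D}{\mathbf{D}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\CLE}{{\rm CLE}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Non-simple $\SLE$ given its range]{Given their range, non-simple $\SLE$ curves are contours of uniform spanning trees}
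\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $\SLE_\kappa$ curve with $\kappa\in(4,8)$ is known not to be determined by its range. We identify the missing randomness for all these values of $\kappa$. Conditionally on the range, with its complementary components labeled left or right, the curve is the contour of the uniform spanning tree of an electrical network, and this network is a deterministic function of the labeled range. In particular, the ways in which the strands of the curve hook up at different places form a determinantal process.
\end{abstract}

\maketitle

\parindent 0 pt
\setlength{\parskip}{0.20cm plus1mm minus1mm}

\section{Introduction}

The Schramm-Loewner evolutions $\SLE_\kappa$ \cite{S00} describe the scaling limits of interfaces in critical planar models. When $\kappa\in(4,8)$, the curve touches itself without filling the domain \cite{RS05}. Miller, Sheffield and Werner \cite{MSW} showed that in this regime the set of visited points does not determine the order of the visits: the conditional law of the curve given its range has no atoms. Their argument exhibits some rearrangements of the curve, and it leaves open what this conditional law is.

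This is the question that we answer here: \emph{given the range, how does one sample the curve?} One does so by drawing a uniform spanning tree.

Let $\eta$ be an $\SLE_\kappa$ from $-i$ to $i$ in the unit disk $\D$. The components of $\D\setminus\eta$ are called \emph{bubbles}, and each lies to the left or to the right of $\eta$. The \emph{oriented range} $\CR$ is the range together with these labels. Let $\CV$ be the set of left bubbles, in which those that touch $\partial\D$ are merged into one element $\partial$. The left side of $\eta$ is a tree of bubbles. This \emph{left tree} $\CT$ has $\CV$ as its set of branch points, and $\eta$ is its contour. The \emph{shape} of a tree on a finite set $W_0$ is the combinatorial tree whose vertices are $W_0$ and the branch points of the subtree that $W_0$ spans. Together with $\CR$, the shapes of $\CT$ on the finite subsets of $\CV$ determine $\eta$.

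A metric $\rho$ on $\CV$ is a \emph{resistance metric} if, on each finite $W\subset\CV$, it is the effective resistance of an electrical network with vertex set $W$. This network is unique \cite{Kigami}. We write $T_W$ for its uniform spanning tree (UST), chosen with probability proportional to the product of its conductances.

\begin{theorem}[$\SLE_\kappa$ given its range is a UST contour]
\label{thm:main}
Fix $\kappa\in(4,8)$. There is a resistance metric $\rho$ on $\CV$, which is a measurable function of $\CR$, such that almost surely the following holds. For every finite $W_0\subset\CV$, the law of the shape of $T_W$ on $W_0$ converges in total variation, as $W\uparrow\CV$, to the conditional law given $\CR$ of the shape of $\CT$ on $W_0$.
\end{theorem}

When $\kappa\le\kappa_0\approx5.6158$, the labels are a function of the range, because the adjacency graph of the bubbles is connected and bipartite \cite{GP}. For these values, which include the FK-Ising value $16/3$, the theorem therefore describes the law of $\eta$ given its bare range. For larger $\kappa$ the labels are part of the conditioning.

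Our second result identifies the edges of the network. A \emph{quad} is a closed Jordan domain $Q\subset\D$ whose boundary consists of four arcs that lie, in cyclic order, on the boundaries of bubbles $A,B,A',B'$. These \emph{sides} are required to be distinct, to lie outside $Q$ and not to touch $\partial\D$, with $A,A'$ left bubbles and $B,B'$ right bubbles. The curve enters and leaves $Q$ through its four corners, and its two strands can hook up in two ways. We call $Q$ \emph{open} if $\CT$ joins $A$ to $A'$ inside $Q$, and \emph{closed} otherwise. For $x,y\in\CV$, let $I_{xy}(Q)$ be the conditional probability given $\CR$ that the path of $\CT$ from $x$ to $y$ crosses $Q$ from $A$ to $A'$, minus that for the opposite direction.

The left and right outer boundaries of $\eta$ enclose a string of \emph{outer beads}. The pieces of $\eta$ in them are independent and have the same law up to conformal maps, so it is enough to describe the beads that stay away from $\partial\D$.

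\begin{theorem}[Hookups are determinantal]
\label{thm:det}
Fix $\kappa\in(4,8)$. The oriented range assigns a conformally invariant conductance $c(Q)\in(0,\infty)$ to each quad, with the following properties. In every outer bead whose closure lies in $\D$, one can take
\begin{equation}
\label{eq:rho}
\rho(x,y)=\sup\sum_Q I_{xy}(Q)^2/c(Q),
\end{equation}
where the supremum is over finite families of disjoint quads that contain neither $x$ nor $y$. For disjoint quads $Q_1,\dots,Q_k$ in such a bead, with left sides $A_i,A_i'$,
\begin{equation}
\label{eq:det}
\p[Q_1,\dots,Q_k\text{ are open}\mid\CR]=\det\big[\sqrt{c(Q_i)c(Q_j)}\,G_{ij}\big]_{i,j\le k},
\end{equation}
where $2G_{ij}=\rho(A_i,A_j')+\rho(A_i',A_j)-\rho(A_i,A_j)-\rho(A_i',A_j')$.
\end{theorem}

The right bubbles carry the dual network, with conductances $1/c(Q)$.

Besides \cite{MSW}, whose switching lemma is one of our inputs, the closest work is the construction by Miller and Yuan \cite{MY} of a resistance form on the gasket of the conformal loop ensemble $\CLE_\kappa$. That form scales with a positive exponent, and it lives on a set that can be cut into small pieces at finitely many points. The range of $\SLE_\kappa$ need not have this property: for $\kappa$ close to $8$ it contains a Sierpi\'nski carpet \cite{LZ}. Our proof does not distinguish between these situations. It relies on the multichordal $\CLE$ of Ambrosio, Miller and Yuan \cite{AMY}, and its last step adapts an identity of Cao \cite{Cao} for loop-erased walks.

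The idea of the proof is as follows. If we erase the curve inside finitely many disjoint quads, then their states form the UST of a finite network. This network depends on the part of the curve that was not erased, and the task is to show that this dependence disappears as the number of quads grows. Take two conditionally independent curves with the same oriented range. Every level line of the potential in the first network crosses every current line in the second. The crossings inside the quads give, by the Cauchy-Schwarz inequality, exactly the comparison that we want between the two effective resistances. We bound the other crossings by the energy that lies outside the quads, and we show that this energy tends to zero. Both steps are length-area arguments at a positive density of scales, in the spirit of work on quasiconformality and removability \cite{HK,MMQ}.

\section{Preliminaries}

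Throughout, $\kappa\in(4,8)$ is fixed and statements about $\eta$ hold almost surely. Everything that we say about left bubbles also holds for right bubbles.

\subsection{The lattice analogy}

The following observation is not used in the proofs, but it explains the result. The edges traced by a critical FK interface form a graph in which the double points have degree four. The other ways to trace this graph by one non-crossing curve all have the same weight, and they are classically in bijection with the spanning trees of the graph of left faces. A discrete interface is therefore a UST contour, given its range.

This does not pass to the limit by itself. The discrete range contains microscopic information, and the limiting resistances could depend on it. One would then only obtain a mixture of spanning tree laws, which in general satisfies no identity like \eqref{eq:det}. The main point of Theorem~\ref{thm:main} is that there is no such mixture.

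\subsection{Bubbles, trees and beads}

We use three groups of known facts.

\textbf{(S1)} The range has zero area and $\eta$ has no triple points. Bubbles are Jordan domains, and only finitely many have diameter larger than a given number. Two bubbles on the same side have disjoint closures. A common boundary point of a left and a right bubble is visited only once. See \cite{RS05,MWu} and \cite[Section~2.2]{GP}.

\textbf{(S2)} In a suitable parameterization, $\eta$ is coded by two independent $\alpha$-stable processes $L$ and $R$ without positive jumps, where $\alpha=\kappa/4$; see \cite{DMS} and \cite[Section~2.2]{GP}. The left bubbles correspond to the jumps of $L$. Let $E_A$ be the set of times at which $\eta$ traces $\partial A$. Read backwards from the jump, $E_A$ is a piece of the range of a $1/\alpha$-stable subordinator. Since $2/\alpha>1$, two independent such sets meet with positive probability, and their intersection is perfect. Hence $\partial A\cap\partial B$ has no isolated points when $A$ is a left and $B$ a right bubble.

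The tree $\CT$ is the stable tree coded by $L$. It is a compact quotient of the time interval, and its points are the elements of $\CV$ and single points of the range. Its branch points are the elements of $\CV$, and they are dense in each of its arcs.

The shapes of $\CT$ determine the point of $\partial A$ at which each branch at $A$ is attached, as a limit of bubbles on that branch. They therefore determine the order in which the left bubbles are closed. The closing times are dense, so they determine $\eta$.

\textbf{(S3)} A \emph{bead} between a left bubble $A$ and a right bubble $B$ is a bounded component of the complement of $\ol A\cup\ol B$. A \emph{chain} is the union of the closed beads and touching points that lie between two touching points of $A$ and $B$. Given the outer boundaries of $\eta$, its pieces in the outer beads are independent $\SLE_\kappa(\kappa/2-4;\kappa/2-4)$ curves \cite[Proposition~7.30]{IG1}. The same holds for the beads of a chain, given the rest of $\eta$. Indeed, they are outer beads of the part of $\eta$ between a forward and a backward stopping time, and this part is an $\SLE_\kappa$ by reversibility \cite{IG3}. In particular, \emph{given $\CR$, the pieces of $\eta$ in disjoint chains are independent of each other and of the rest of $\eta$.}

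\subsection{Quads}

By (S2), each corner of a quad is a limit of touching points that lie outside the quad. Call a quad \emph{prime} if no bubble inside it touches two opposite sides, and if it is not contained in a bead between two adjacent sides.

\begin{lemma}
\label{lem:laminar}
Let $Q,Q'$ be quads. If no side of $Q$ is contained in $Q'$, then $Q'\subset Q$ or $Q\cap Q'=\emptyset$. If some side of $Q$ is contained in $Q'$ and $Q'$ is prime, then $Q\subset Q'$. In particular, two prime quads are nested or disjoint.
\end{lemma}

\begin{proof}
In the first case $\partial Q$ misses the interior of $Q'$, so either $Q'\subset Q$ or the interiors are disjoint. If they are disjoint, a common point would be a corner of both quads, hence an isolated touching point. This is impossible.

In the second case, consider a maximal run of consecutive sides of $Q$ that are contained in $Q'$. The sides of $Q$ just before and after the run touch $Q'$, so they are sides of $Q'$. A run of length one would touch two opposite sides of $Q'$, which is excluded. For a longer run, $\partial Q$ lies in the union of $Q'$ and the closures of at most two adjacent sides of $Q'$. The bounded components of the complement of this union are beads between these two sides. Since $Q'$ is not in such a bead, and the interior of $Q$ is connected and meets $Q'$, we get $Q\subset Q'$.
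\end{proof}

\begin{lemma}
\label{lem:exist}
Let $A$ be a left bubble that does not touch $\partial\D$. Every branch of $\CT$ at $A$ leaves $A$ through prime quads that have $A$ as a side, and that are arbitrarily small together with their three other sides.
\end{lemma}

\begin{proof}
Every branch at $A$ begins along the path from $\eta(q)$ to $\partial$, in one of its two directions, for some rational time $q$. We recall the spinal description of this path \cite{DLG,CK}. In local time, its bubbles form a Poisson process. The path splits the boundary of each into arcs of lengths $u\Delta$ and $(1-u)\Delta$, where $u$ is uniform and $\Delta$ has intensity proportional to $\Delta^{-\alpha}d\Delta$. The times at which $\eta$ traces these arcs, before and after $q$, are the images of the accumulated lengths under two independent $1/\alpha$-stable subordinators. Locally, this description is the same in both directions.

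Work under the Palm measure of $A$. Let $s$ and $t$ be the two times at which $\eta$ visits the point where the branch is attached. Near $s$ and $t$, the time sets of the bubbles of the path and the increments of $R$ are described by independent stable processes started from zero. Their law is scale invariant and their germ $\sigma$-field is trivial.

Consider the event that there are a bubble $A'$ on the branch and right bubbles $B,B'$ such that:
\begin{itemize}
\item $E_B$ lies within $\delta$ of $s$, $E_{B'}$ lies within $\delta$ of $t$, and $E_{A'}$ lies in the union of these two windows;
\item each of $E_B$ and $E_{B'}$ meets $E_A$, $E_{A'}$ and the gap between them;
\item no bubble of the path between $A$ and $A'$ touches both $B$ and $B'$.
\end{itemize}
This has positive probability. Indeed, given $L$, the regenerative set $E_B$ can hit $E_A$ and $E_{A'}$ because $2/\alpha>1$, and it can jump over a prescribed interval. We can thus split the path between $A$ and $A'$ in two, and ask $B$ to avoid one half and $B'$ the other. By scaling and the zero-one law, the event occurs for arbitrarily small $\delta$.

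The four bubbles then bound a small quad through which the branch leaves $A$. A left bubble inside it that touches $B$ and $B'$ would be on the path. A right bubble inside it that touches $A$ and $A'$ would have its times interlaced with $E_B$ or $E_{B'}$. Finally, two adjacent sides touch in only one of the windows, so their beads do not contain the quad. The quad is therefore prime.
\end{proof}

\subsection{Multichordal $\CLE$}

Consider a simply connected domain with $2N$ marked boundary points and a planar pairing $\beta$ of these points in the exterior. The multichordal $\CLE_\kappa$ of \cite{AMY} consists of $N$ chords joining the marked points, together with independent nested $\CLE_\kappa$'s in the components of their complement. For $N=1$ this is $\eta$ with a $\CLE_\kappa$ in each bubble, which we denote by $\Gamma$. We use the following results.

\textbf{(C1)} \cite[Theorems~1.3 and~1.6, and (1.1)]{AMY}; see also \cite{MSW,MWe}. The law is conformally invariant, and it is preserved when a chord is grown up to a stopping time. Every planar pairing of the chords has positive probability. Given this pairing, the law does not depend on $\beta$, and each chord is an $\SLE_\kappa$ given the others. Given all the other chords, two chords in the same component are bichordal, with the induced exterior pairing. For $N=2$, the law is a measure that does not depend on $\beta$, weighted by $\mathsf n^{\#\text{loops}}$. Here $\mathsf n=-2\cos(4\pi/\kappa)$, and the loops are those formed by the chords and $\beta$.

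\textbf{(C2)} \cite[Section~1.2]{AMY}. Let $U,V$ be simply connected with $\ol U\subset V$. The \emph{exploration} for $(U,V)$ discovers the loops and chords that meet the complement of $V$, up to the points where they hit $\ol U$. The undiscovered component containing $U$ has finitely many marked points. Given the exploration, the configuration in it is a multichordal $\CLE_\kappa$.

\textbf{(C3)} \cite[Section~4]{AMY}. Explore across the successive dyadic annuli around a point $z$. Call the scale $2^{-j}$ \emph{$s$-separated} if its marked points are at mutual distance at least $s2^{-j}$. For every $b$ there are $s,C>0$ such that, for every multichordal $\CLE_\kappa$, the probability that $w$ given consecutive scales inside the domain all fail to be $s$-separated is at most $Ce^{-bw}$.

\textbf{(C4)} \cite{AMY}. If marked domains converge in the Carath\'eodory sense, with distinct limiting marked points, then the laws of the configuration in a compact subset of the limit converge in total variation.

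\textbf{(C5)} \cite[proof of Lemma~4.5]{MSW}. For $N=2$ in the disk with marked points $\pm1,\pm i$, the laws of the oriented union of the two chords under the two pairings are not mutually singular. (The coupling in \cite{MSW} changes the chords only in a set whose diameter tends to zero, so it preserves the labels as well as the union.)

An $\SLE_\kappa$ stays in a given tube, and hits a given boundary arc infinitely often, with positive probability \cite{MWu}. By resampling one chord at a time, we see that two chords that border a common face of the pairing meet in more than one point with positive probability.

\subsection{Spanning trees}

Let $T$ be the UST of a finite network with conductances $c(e)$, and let $C(X,Y)$ denote effective conductance. We refer to \cite{LP} for Kirchhoff's formula and the transfer current theorem \cite{BP}. We also use the Feder-Mihail inequality \cite{FM}: identifying vertices makes the edge set of $T$ stochastically smaller.

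\begin{lemma}
\label{lem:ust}
Let $X,Y$ be sets of vertices and $F$ a set of edges.
\begin{enumerate}[(i)]
\item $\p[\text{every path of $T$ from $X$ to $Y$ uses $F$}]\le c(F)/C(X,Y)$.
\item Put a vertex $a\notin Y$ at potential $1$ and $Y$ at potential $0$. Let $\nu$ be the current that leaves $a$ through edges not in $F$. Then
\[\nu\le C(a,Y)\,\p[\text{$T$ has a path from $a$ to $Y$ whose first edge is not in $F$}].\]
\item If $u$ is harmonic off $Y\cup\{a\}$, then $\sum_{e\sim a,\,e\notin F}c(e)|du(e)|\le(\nu\CE)^{1/2}$, where $\CE$ is the energy of $u$ on the edges with an endpoint outside $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The event in (i) is decreasing, so we may collapse $X$ and $Y$ to two vertices. Removing an edge $e$ from the path between them leaves a forest that separates them. Hence $e$ is on this path with probability at most $c(e)/C(X,Y)$.

The event in (ii) is increasing. When $Y$ is collapsed, its probability is $\nu/C(a,Y)$ by Kirchhoff's formula.

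For (iii), let $H$ be harmonic measure on $Y\cup\{a\}$. For $b\in Y$, let $\nu_0(b)$ be the sum of $c(e)H(y,b)$ over the edges $e=ay$, and let $\nu_1(b)$ be the same sum over $e\notin F$. The left side is at most $\sum_b\nu_1(b)|u(b)-u(a)|$, and $\sum_b\nu_1(b)=\nu$. Now $\nu_0(b)$ is the conductance between $a$ and $b$ after the other vertices are eliminated, so $\sum_b\nu_0(b)(u(b)-u(a))^2\le\CE$. Conclude by Cauchy-Schwarz.
\end{proof}

The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}
\label{lem:trace}
Let $W_0\subset W$ be sets of vertices, and let $T_W$ be the UST of the network on $W$ that has the same effective resistances. If $\sigma$ is a shape on $W_0$ with all its vertices in $W$, then $\p[T\text{ has shape }\sigma]\le\p[T_W\text{ has shape }\sigma]$.
\end{lemma}

\section{Good scales}

\subsection{Local variables}

Squares are half-open and dyadic, and $S_k(z)$ is the square of side $2^{-k}$ containing $z$. For a square $S$ of side $r_S$, let $\CB_S(\lambda)$ be the concentric disk of radius $\lambda r_S$, and let $\CA_S(\lambda,\lambda')$ be the annulus between two such disks. The \emph{exploration at $S$} is the one for $U_S=\CB_S(4)$ and $V_S=\CB_S(8)$. It generates a $\sigma$-field $\CH_S$ and leaves a marked domain $D_S$. We write $\CH_S^+$ when the pairing of the chords of $D_S$ is added. Note that $\CH_S\subset\CH_{S'}$ if $S'\subset S$ and $r_{S'}\le r_S/4$.

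The \emph{picture} in an annulus is the collection of all the loops and arcs of $\Gamma$ in it, rescaled by the similarity that maps $S$ to the unit square. A family of almost surely finite random variables $(\xi_S)$ is \emph{local} if, for some $2\le\lambda<\lambda'$, the picture in $\CA_S(\lambda,\lambda')$ determines a finite list of values that contains $\xi_S$, by a rule that does not depend on $S$. Thus $\xi_S$ may depend on the picture and on finitely many further choices, such as which long arcs belong to $\eta$.

A property of squares holds \emph{with density at least $a$} if almost surely the following is true for each compact $K\subset\D$ and each large $k_0$. For all large $J$ and all $z\in K$, the property holds for $S_k(z)$ for at least $aJ$ values of $k\in[k_0,k_0+J)$.

\begin{proposition}
\label{prop:ld}
Let $(\xi_S)$ be local and $a,b>0$. There are $M,C$ such that, along any given sequence of $J$ successive squares, $\xi_S>M$ occurs $aJ$ times or more with probability at most $Ce^{-bJ}$. The bound holds for any multichordal $\CLE_\kappa$, and in particular conditionally on an earlier exploration. Consequently $\xi_S\le M$ with density at least $1-a$, for a suitable $M$.
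\end{proposition}

\begin{proof}
We may replace $\xi_S$ by the largest finite value in the list, which is a function $f$ of the picture. Let $z$ be a point in all the squares. Take $b'$ large and $s,C$ as in (C3), then $w$ with $Ce^{-b'w}\le e^{-b'w/2}$, and $k_1$ with $2^{k_1}\ge8\lambda'$. Call $k$ \emph{covered} if one of the scales $2^{-j}$ with $k-k_1-w\le j\le k-k_1$ is $s$-separated.

If $aJ/2$ values of $k$ are not covered, there are about $aJ/(4w)$ or more disjoint runs of $w$ scales that are not separated. By (C2), (C3) and a union bound, this has probability at most a constant times $2^Je^{-ab'J/8}$.

The $s$-separated marked domains, viewed at the scale of $S_k(z)$, form a precompact family. By (C4), $f$ is tight under the corresponding laws. So, given the exploration at scale $2^{-(k-k_1-w)}$, the probability that $k$ is covered and $f>M$ is at most some $p(M)$ that tends to $0$. This event is determined by the exploration a bounded number of scales further in. Splitting the values of $k$ into residue classes, we see that it occurs $aJ/2$ times with probability at most a constant times $2^Jp(M)^{a'J}$, where $a'>0$ does not depend on $M$.

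Choosing $b'$ and then $M$ large gives the bound. The density statement follows by taking $b>\log4$.
\end{proof}

\subsection{Necks}

A set \emph{crosses} an annulus if it meets both of its boundary circles. Two left bubbles that come very close to each other create a large conductance, which no annulus around that place can control. The next result shows that this is avoided at enough scales. Its first step is a version of the counting argument for five-arm points in percolation \cite{KSZ}.

\begin{proposition}
\label{prop:neck}
For every $\lambda\ge2$ there are $\lambda'>\lambda$ and $c_0>0$ such that, with density at least $c_0$, at most one left bubble and at most one right bubble cross $\CA_S(\lambda,\lambda')$.
\end{proposition}

\begin{proof}
\emph{Step 1: long necks are rare.} Let $S'\subset S$ with $r_{S'}\le r_S/4$. A \emph{neck} between $S$ and $S'$ consists of two disjoint curves from $\partial V_S$ to $\partial U_{S'}$, contained in bubbles on the same side of $\eta$, such that each of the two regions between them contains an arc of $\eta$ from $\partial V_S$ to $\partial U_{S'}$. Let $N(S,S')$ be the event that a neck has positive probability given $\CH_{S'}$.

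Let $\xi_{S'}$ be the smallest integer $m$ with the following property. For every exterior pairing, every pairing of the chords of $D_{S'}$, and any two of its links that border a common face, the probability that the chords realize this pairing and that these two chords meet in a set of diameter at least $r_{S'}/m$ is at least $1/m$. This variable is local. Fix $m$ as in Proposition~\ref{prop:ld}, with $a=1/4$ and $b=2$.

Suppose that there is a neck. Since its two curves are on the same side of $\eta$, each region contains an even number of the marked points of $D_{S'}$ that belong to $\eta$. Between two consecutive marked points of $\eta$ there is an even number of other marked points. Pair the latter consecutively, and pair the points of $\eta$ consecutively within each region. All the links between points of $\eta$ then border a common face.

With this new pairing, the two arcs of the neck belong to chords $\gamma,\gamma'$ of $D_S$ that stay in their respective regions outside $V_{S'}$. Hence, on $N(S,S')\cap\{\xi_{S'}\le m\}$, there is a conditional probability at least $1/m$ given $\CH_{S'}$ that two chords of $D_S$ have an intersection that lies in $V_{S'}$ and has diameter at least $r_{S'}/m$. A given pair of chords can do this for only boundedly many squares $S'$. Therefore, summing over the squares $S'$ at least $\ell$ generations below $S$,
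\begin{multline*}
\sum_{S'}\p[N(S,S'),\,\xi_{S'}\le m\mid\CH_S]\\
\le C(m)\,\E\big[\#\{(\gamma,\gamma'):0<\diam(\gamma\cap\gamma')\le2^{4-\ell}r_S\}\mid\CH_S\big].
\end{multline*}
The number of chords of $D_S$ is finite and $\CH_S$-measurable, so the right side tends to $0$ as $\ell\to\infty$. Let $\ell_S\ge2$ be the first $\ell$ for which it is at most $1/100$ for every exterior pairing. This variable is local. Fix $\ell$ as in Proposition~\ref{prop:ld}, again with $a=1/4$ and $b=2$. Call $S$ \emph{good} if $\xi_S\le m$ and $\ell_S\le\ell$.

\emph{Step 2: many blocks have no neck.} Given $z$ and a good square $S\ni z$, let the \emph{successor} of $S$ be the first good square $S'\ni z$ at least $\ell$ generations below it. We distinguish three types of successors.
\begin{enumerate}[(1)]
\item Those for which $N(S,S')$ holds. Their expected number given $\CH_S$ is at most $1/100$.
\item Those more than $\ell+\ell'$ generations below $S$. Their expected number given $\CH_S$ is at most $C4^\ell\sum_{w\ge\ell'}4^we^{-2w}$. We fix $\ell'$ so that this is at most $1/100$.
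\item The others. There are at most $4^{\ell+\ell'+1}$ of them.
\end{enumerate}
Starting from a given good square, the expected number of sequences of $n$ successors with at most $fn$ of type (3) is at most $3^n100^{-(1-f)n}4^{(\ell+\ell'+1)fn}$. This is less than $2^{-n}$ for a small $f>0$. So for large $n$ every sequence has more than $fn$ steps of type (3). Good squares have density at least $1/2$, so $J$ generations contain at least $J/(3\ell)$ steps. It follows that, for every $z$, they contain a positive proportion of disjoint blocks, of length at most $\ell+\ell'$, that have no neck.

\emph{Step 3.} If $\lambda'$ is large, then with positive density the annulus $\CA_S(\lambda,\lambda')$ contains three such blocks $V_{S'}\setminus U_{S''}$ with disjoint closures. Suppose that two distinct bubbles on the same side cross this annulus. Draw a crossing curve in each, and consider one of the two regions between them. This region contains a point of $\eta$ between any two blocks. To get there, $\eta$ must cross one of these two blocks within the region. So $\eta$ crosses all blocks but at most one within each region. Some block is then crossed within both regions and has a neck, which is a contradiction.
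\end{proof}

\subsection{Regular quads}

A prime quad $Q$ is \emph{$\theta$-regular} if there is a Jordan curve that passes successively through its four sides, meets the range in only four points, and stays at distance between $\theta\diam Q$ and $\diam Q$ from $Q$, which it surrounds. Between this curve and $Q$ there are only the four sides and four chains. The sides of such a quad have diameter at least $\theta\diam Q$. Every prime quad is $\theta$-regular for some $\theta>0$.

\begin{lemma}
\label{lem:regular}
There is a deterministic $\theta\in(0,1)$ such that the quads in Lemma~\ref{lem:exist} can be taken to be $\theta$-regular.
\end{lemma}

\begin{proof}
Fix rational points $a,b$. Let $A$ be the bubble containing $a$, and let $w$ be the point where the branch leading to the bubble of $b$ is attached to $A$. We work on the event that these are distinct left bubbles and that $A$ does not touch $\partial\D$. For a small square $S$, let $E_S^\theta$ be the event that $w\in S$ and that this branch leaves $A$ through a $\theta$-regular quad, which has $A$ as a side and lies in $U_S$ with its other three sides.

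If $\p[w\in S\mid\CH_S^+]>0$, let $\xi_S$ be the smallest integer $m$ such that $\p[E_S^{1/m}\mid\CH_S^+]\ge1/m$. Otherwise set $\xi_S=0$. This is finite by Lemma~\ref{lem:exist}. The event $E_S^\theta$ depends on the configuration outside $\CB_S(9)$ only through finitely many choices: how the long arcs and the crossing parts of bubbles are connected, and where $a$ and $b$ lie relative to them. So $\xi_S$ is local, with a list that does not depend on $a,b$. Choose $m$ such that $\xi_S\le m$ with density at least $1/2$, and set $\theta=1/m$.

Let $E$ be the event that the branch leaves $A$ through a $\theta$-regular quad as in Lemma~\ref{lem:exist}, of size less than a given number. Let $\Gamma'$ be obtained by resampling $\Gamma$ given $\CH_S^+$. Restrict the law of $(\Gamma,\Gamma')$ to $\{w(\Gamma)\in S,\ \Gamma'\in E_S^\theta\}$, and sum over the squares of side $2^{-j}$. Both marginals of the resulting measure $\Pi_j$ are at most $\p$, and the two curves are at uniform distance at most $2^{4-j}$. Approximating $1_E$ by continuous functions, we get $\Pi_j[\Gamma\notin E,\Gamma'\in E]\to0$.

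For large $j$ we have $\Gamma'\in E$ under $\Pi_j$, so this quantity is at least $m^{-1}\p[E^c,\ \xi_{S_j(w)}\le m]$. Averaging over $j$ gives $\p[E^c]=0$.
\end{proof}

We fix this $\theta$ from now on and simply say \emph{regular}.

\section{The conductance of a quad}

Consider a bichordal $\CLE_\kappa$ in a marked domain $D$, whose four boundary arcs are labeled alternately left and right. Let $K$ be the oriented union of the two chords, and call \emph{open} the pairing that does not separate the two left arcs. By (C1), the odds of the open pairing given $K$ are $\varphi(D,K)\mathsf n^{\pm1}$, where $\varphi\in[0,\infty]$ is conformally invariant and does not depend on the exterior pairing. We first strengthen (C5) to an almost sure statement.

\begin{lemma}
\label{lem:switch}
On the event that the two chords meet inside $D$, we have $0<\varphi(D,K)<\infty$ almost surely.
\end{lemma}

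\begin{proof}
In any marked domain, $0<\varphi<\infty$ with positive probability. Indeed, as in \cite[Lemma~3.4]{MSW}, we can grow one chord until the marked domain becomes conformally symmetric, and then apply (C5).

Let $F$ be the event that the chords meet inside $D$ and $\varphi\in\{0,\infty\}$. Say that two chords of $D_S$ are \emph{flippable} if they lie in the same component of the complement of the other chords of $D_S$, and if their value of $\varphi$ in this component is in $(0,\infty)$. Suppose that they are parts of the two different chords of $D$. Resampling their pairing given their oriented union preserves the law and preserves $K$, and it changes the pairing in $D$ with positive probability. So almost surely $F$ does not occur in this case.

Let $\xi_S$ be the largest reciprocal of the nonzero probabilities, over all pairings of the chords of $D_S$ and all choices of two links, that these two chords are flippable given the pairing. This variable is local. If the chords of $D$ meet at $w\in S$, then by the first paragraph the probability that corresponds to the two chords through $w$ is almost surely nonzero.

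Suppose that $\p[F]>0$. By Proposition~\ref{prop:ld}, there are $m$ and $p>0$ such that the following holds for infinitely many $j$. There is a sublattice of the squares of side $2^{-j}$, with disjoint disks $V_S$, such that with probability at least $p$ the event $F$ occurs and the chords meet in a square of this sublattice with $\xi_S\le m$. Let $\CG_j$ be generated by the joint exploration at these squares and by the pairings in them. On this event, $\p[F\mid\CG_j]\le1-1/m$. But $\CG_j$ determines the chords of $D$ up to distance $2^{4-j}$, so $\p[F\mid\CG_j]\to1_F$ in probability. This is a contradiction.
\end{proof}

Finitely many disjoint quads define a graph. Its vertices are the components of what remains of $\CT$ when the parts inside the quads are removed. Each quad is an edge that joins the vertices containing its two left sides. The right tree gives the planar dual graph. Both depend only on the arcs of $\eta$ outside the quads, regarded as an unordered collection. The ways to hook up these arcs into one curve correspond to the spanning trees, formed by the open quads.

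\begin{proposition}
\label{prop:gibbs}
There are numbers $c(Q)\in(0,\infty)$, which are functions of $\CR$, with the following properties.
\begin{enumerate}[(i)]
\item Choose finitely many disjoint quads as a function of $\CR$. Given $\CR$ and the arcs of $\eta$ outside them, the open ones form the UST of the graph above with conductances $c$.
\item The number $c(Q)$ is a conformally invariant function of the restriction of $\Gamma$ to any neighborhood of $Q$, and of the set of its arcs that belong to $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{frame} for $Q$ is a pair $(U,V)$ with $Q\subset U$ as follows. The domain $V$ meets only $Q$, its sides and four chains at its corners. Each chain has a touching point $p$ such that the part of the chain between $Q$ and $p$ lies in $V$, and the rest avoids $\ol U$. Being a frame is a property of $\CR$, and every quad has frames made of rational polygons in each of its neighborhoods.

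After the exploration for a frame, exactly two chords belong to $\eta$. They meet inside $Q$, because the sides of $Q$ are distinct. Let $\varphi_Q$ be their value of $\varphi$ in the complement of the other chords. It lies in $(0,\infty)$ by Lemma~\ref{lem:switch}.

Fix pairs $(U_i,V_i)$ with disjoint $V_i$, and four marked points of each exploration. Let $\CG$ be generated by the joint exploration, the other chords, and the oriented unions of the chosen pairs of chords. Let $X_i\in\{0,1\}$ indicate whether the $i$th pair is open, and let $\varphi_i$ be its value of $\varphi$. By (C1) and (C2), the odds of $X_i=1$ given $\CG$ and the other $X_j$ are $\varphi_i\mathsf n^{\pm1}$, where the exponent is the change in the number of loops. When all the $\varphi_i$ lie in $(0,\infty)$, the law of $X$ given $\CG$ is therefore proportional to $\mathsf n^{\#\text{loops}}\prod_i\varphi_i^{X_i}$.

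Restrict to the event that the $(U_i,V_i)$ are frames for quads $Q_i$ and that the chosen chords are those of $\eta$. Given $\CG$, this selects the values of $X$ for which the arcs form one curve. We obtain the UST with conductances $\varphi_{Q_i}$.

Let $\CG_0$ be generated by $\CR$ and the arcs of $\eta$ outside the quads and their chains. On our event, $\CG$ contains $\CG_0$. The remaining information in $\CG$ is a function of $\CG_0$, the pieces of $\eta$ in the chains, and the $\CLE$ loops. By (S3), these pieces and loops are independent of $(X,\CG_0)$ given $\CR$. Hence $X$ has the same conditional law given $\CG_0$, given $\CG$, and given the $\sigma$-field in (i). It remains to show that $\varphi_Q$ is a function of $\CR$ that does not depend on the frame.

Call two disjoint quads \emph{partners} if switching both of them gives a single curve again. Suppose that $Q$ is open; the other case is symmetric. Every quad $Q'$ outside $Q$ that is crossed by the path of the right tree between the right sides of $Q$ is a partner of $Q$. By Lemma~\ref{lem:exist}, we can choose $Q'$ and its frame so that no bubble meets both frames and the chains are disjoint.

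On the $\CG_0$-measurable event that $Q$ and $Q'$ are partners, $\varphi_Q/\varphi_{Q'}$ is $\CG_0$-measurable by the previous paragraphs. On the other hand, $\varphi_Q$ is a function of $\CR$, the pieces of $\eta$ in the chains of $Q$, and the loops in the bubbles that meet its frame. The same holds for $Q'$. Given $\CR$, these two sets of data and $\CG_0$ are independent. So $\varphi_Q$ is conditionally constant given $\CR$. Comparing two frames of $Q$ with the same $Q'$ shows that its value does not depend on the frame. We call it $c(Q)$, and (ii) follows from the definition of $\varphi_Q$.
\end{proof}

\section{Finite networks and a priori estimates}

\subsection{Notation}
\label{sec:notation}

Fix $\eps>0$. A \emph{candidate} is a regular quad whose four sides have diameter at most $\eps$. Only finitely many candidates have diameter larger than a given number, because their sides are then large too. So every candidate is contained in a maximal one. We call the maximal candidates \emph{selected}. They are disjoint by Lemma~\ref{lem:laminar}, and we list them as $Q_1,Q_2,\dots$ by decreasing diameter. Lemma~\ref{lem:regular} gives:
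\begin{equation}
\label{eq:dense}
\parbox{0.85\textwidth}{every arc of $\CT$ whose endpoints are not in the interior of a selected quad crosses a selected quad.}
\end{equation}

Let $N_n$ be the network with edges $Q_1,\dots,Q_n$. Let $\CG_n$ be generated by $\CR$ and the arcs of $\eta$ outside these quads. The $\CG_n$ decrease to a $\sigma$-field $\CG_\infty$, and given $\CG_n$ the open edges form the UST of $N_n$.

We \emph{draw} a path of $N_n$ in the plane by following $\CT$ within each vertex, crossing bubbles along arbitrary crosscuts, and crossing each edge from one left side to the other. Paths may begin and end anywhere. The \emph{modulus} of a family of drawn paths is the infimum of $\sum_ec(e)g(e)^2$ over the weights $g\ge0$ for which the edges met by each path have total weight at least $1$. If a measure on the family uses each edge $e$ with mass at most $|I(e)|$, then by Cauchy-Schwarz
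\begin{equation}
\label{eq:mod}
\text{total mass}\le\Big(\text{modulus}\times\sum_eI(e)^2/c(e)\Big)^{1/2},
\end{equation}
where the sum is over the edges met by the family. The same definitions apply to the dual network, with conductances $1/c$.

Set $\lambda=30/\theta$. By Proposition~\ref{prop:neck}, we can fix $\lambda'$ and $c_0$ such that, with density at least $c_0$, at most one bubble of each side crosses $\CA_1$, where
\[\CA_1=\CA_S(2\lambda,\lambda'/2),\qquad\CA_2=\CA_S(\lambda,\lambda'),\qquad\CA_3=\CA_S(4,6\lambda'/\theta).\]
We call such squares \emph{neck-free}. We call $S$ \emph{admissible} if every selected quad that meets $\CA_S(\lambda/2,2\lambda')$ is contained in $\CA_3$. A \emph{controlled arc} for $S$ is a drawn path in $\ol{\CA_2}$ that joins its two circles, enters no left bubble that crosses $\CA_1$, and meets only edges contained in $\CA_3$. We only consider squares for which $\CA_3$ is small compared with $\eps$ and with its distance to $\partial\D$.

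The variables below are functions of the part of the sequence $(N_n)$ that lies in $\CA_3$. Let us check that this part is determined, up to finitely many choices, by the picture in a slightly larger annulus. The first choices say which of the finitely many long arcs belong to $\eta$, and how they are oriented. The next ones concern the finitely many long parts of bubbles. They say which of these belong to the same bubble, which can be sides of candidates, and which of the large gaps between them are beads. These choices determine the small candidates. The sides of a regular quad are comparable to it in size or larger, so the large candidates can meet $\CA_3$ in only finitely many ways. Finally, the conductances are given by Proposition~\ref{prop:gibbs}(ii). \emph{Such variables are therefore local as soon as they are almost surely finite.}

\subsection{Upper bounds on conductances}

In the next lemma, a bubble is identified with its closure, and $\partial$ with the union of the left boundary arc and the closures of its bubbles.

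\begin{lemma}
\label{lem:cut}
Let $K,K'$ be disjoint compact sets, chosen as a function of $\CR$, such that no element of $\CV$ meets both. Let $X_n,Y_n$ be the sets of vertices of $N_n$ that meet $K,K'$. Then $\limsup_nC(X_n,Y_n)<\infty$.
\end{lemma}

\begin{proof}
Let $E_m$ be the event that every arc of $\CT$ from $K$ to $K'$, with endpoints outside the interiors of $Q_1,\dots,Q_m$, crosses one of these quads. Some $E_m$ occurs. Otherwise, by compactness, we would obtain a limiting arc of $\CT$ from $K$ to $K'$. It is not reduced to a point, by the assumption on $K$ and $K'$, and it contradicts \eqref{eq:dense}.

By Lemma~\ref{lem:ust}(i), for $n\ge m$,
\[C(X_n,Y_n)\,\p[E_m\mid\CG_n]\le c(Q_1)+\dots+c(Q_m).\]
The conditional probability converges to $\p[E_m\mid\CG_\infty]$, which is almost surely positive on $E_m$.
\end{proof}

\begin{lemma}
\label{lem:mod}
Let $\Lambda_S$ be the $\limsup$, as $n\to\infty$, of the modulus of the controlled arcs for $S$. Then $\Lambda_S<\infty$, so that this variable is local. The same holds for its dual analog $\Lambda_S^*$.
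\end{lemma}

\begin{proof}
Enumerate the pairs $(K_i,K_i')$, formed by a closed rational disk and the complement in $\ol\D$ of a larger one, to which Lemma~\ref{lem:cut} applies. We claim that there is $m$ such that, for all large $n$, each controlled arc meets one of $Q_1,\dots,Q_m$, or passes through vertices that meet $K_i$ and $K_i'$ for some $i\le m$. The lemma follows: take for $g$ the indicator of these quads plus the absolute gradients of the $m$ equilibrium potentials.

If the claim fails, there is a sequence of controlled arcs that violates it for $m\to\infty$. Along a subsequence they converge to a continuum $Z$ that crosses $\CA_2$. If $Z$ has a point that is in no closed left bubble, then a pair $(K_i,K_i')$ around this point gives a contradiction. So $Z$ is covered by the closed left bubbles, which are disjoint. By Sierpi\'nski's theorem, $Z\subset\ol A$ for one bubble $A$.

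This bubble crosses $\CA_1$, so the arcs do not enter it, and they converge to an arc of $\partial A$. By Lemma~\ref{lem:exist} (applied to the right tree if $A$ touches $\partial\D$, or by (S2)), some right bubble $B$ touches $A$ in the interior of this arc. A drawn path that stays near $\partial A$ can only pass this touching point by entering $A$. This is a contradiction.
\end{proof}

\subsection{The current goes through large quads}

Let $I$ be the unit current in $N_n$ between two bubbles whose diameters are much larger than that of $\CA_3$. It has no cycles, so it is the average of a random simple path that uses each edge $e$ with probability $|I(e)|$. We call these paths \emph{current lines}. Write $\CE(S)$ for the sum of $I(e)^2/c(e)$ over the edges in $\CA_3$, and $\CE_m(S)$ for the same sum over those of diameter at least $r_S/m$.

\begin{lemma}
\label{lem:porous}
For each $\zeta>0$ there is a local family of integers $(m_S)$ such that, if $S$ is admissible, then for all large $n$ and all such currents,
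\[\p[\text{the current line contains a controlled arc}]\le\big(m_S\,\CE_{m_S}(S)\big)^{1/2}+\zeta\,\CE(S)^{1/2}.\]
\end{lemma}

\begin{proof}
Let $W$ be a finite set of left bubbles that are contained in $\CA_2$ and in no selected quad. Let $F$ be a finite set of selected quads in $\CA_3$. Let $M_n$ be the modulus of the controlled arcs that avoid $W$ and $F$. For $A\in W$, let $\nu_n(A)$ be the quantity $\nu$ of Lemma~\ref{lem:ust}, where $a$ is the vertex of $A$ and $Y$ is the set of vertices that reach distance $r_S$ from $A$. We will show that $W$ and $F$ can be chosen so that
\begin{equation}
\label{eq:WF}
\limsup_n\Big(M_n^{1/2}+\sum_{A\in W}\nu_n(A)^{1/2}\Big)<\zeta .
\end{equation}
Let $m_S$ be the smallest $m$ for which this can be done with $c(F)\le m$ and with all quads of $F$ of diameter at least $r_S/m$. Set $m_S=1$ if $S$ is not admissible.

This proves the lemma. Indeed, a current line that contains a controlled arc either uses $F$, or uses an edge outside $F$ at some $A\in W$, or contains an arc counted in $M_n$. We bound these three probabilities by Cauchy-Schwarz, Lemma~\ref{lem:ust}(iii) and \eqref{eq:mod}.

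\emph{The term $M_n$.} Let $W$ and $F$ contain all the bubbles and quads as above of diameter at least $t$. Take a controlled arc that avoids them. Consider its piece after its last visit to the inner circle of $\CA_2$ or to a bubble meeting that circle, and before its next visit to the outer circle or to a bubble meeting it. These bubbles do not cross $\CA_1$, and large left bubbles are at positive distance from each other. So the piece has diameter at least some $d>0$ that does not depend on $t$ or $n$. It meets only bubbles and edges of diameter less than $t$.

Choose $M$ such that $\Lambda_{S'}<M$ with density at least $1/2$. Take $k_0$ large, then $J$ large, then $t$ much smaller than $2^{-k_0-J}$. Consider the squares $S'$ of generation in $[k_0,k_0+J)$ that meet the range near $\CA_2$ and satisfy $\Lambda_{S'}<M$. For each, let $g_{S'}$ be a weight for its controlled arcs with energy at most $M$, which exists when $n$ is large. Put
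\[g=J^{-1}\sum_{S'}r_{S'}\,g_{S'}.\]
Every point of the piece is within $t$ of a point of the range, and that point lies in at least $J/2$ of these squares. The piece contains a controlled arc for each such square. Projecting on a coordinate axis, we see that the piece has $g$-length at least $d/20$.

Within one generation, the supports of the $g_{S'}$ have bounded overlap. By convexity, the energy of $g$ is at most a constant times $M$ times the area of the $2^{1-k_0}$-neighborhood of the range. This area tends to $0$ with $2^{-k_0}$. So $\limsup_nM_n$ is as small as we wish for a suitable $t$.

\emph{The terms $\nu_n(A)$.} Now fix $W$ and enlarge $F$. Only finitely many branches of $\CT$ at $A$ reach distance $r_S$. By Lemma~\ref{lem:regular}, each leaves $A$ through a candidate with side $A$. The selected quad containing this candidate also has $A$ as a side, and it lies in $\CA_3$ by admissibility. So the event $E_F$ that all these branches begin in quads of $F$ increases to an almost sure event as $F$ grows. By Lemma~\ref{lem:ust}(ii),
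\[\limsup_n\nu_n(A)\le\limsup_nC(a,Y)\cdot\p[E_F^c\mid\CG_\infty].\]
The first factor is finite by Lemma~\ref{lem:cut}, and the second tends to $0$ as $F$ grows. This proves \eqref{eq:WF}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:det}}

Until the last paragraph of this section, we work in an outer bead whose closure lies in $\D$. Such beads exist with positive probability, and each lies between one left and one right bubble. The part of $N_n$ in the bead is attached to the rest only at $\partial$, which we represent by the left side of the bead.

\subsection{Current lines and level lines}

Fix two left bubbles $x\ne y$ in the bead or equal to its left side, neither contained in a selected quad. By \eqref{eq:dense}, they belong to different vertices of $N_n$ for large $n$. Let $\rho_n$ be the effective resistance between them, $I$ the unit current, and $u$ the potential with $u(x)=0$ and $u(y)=1$. The normalized energy
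\[\mu_n(e)=|du(e)||I(e)|=\frac{I(e)^2}{c(e)\rho_n}=\rho_n\,c(e)\,du(e)^2\]
is a probability measure on the edges. We write $\mu_n(S)$ for the mass of the edges in $\CA_3$.

For almost every $s\in(0,1)$, the edges on which $u$ crosses the value $s$ form a simple cycle of the dual network that separates $x$ from $y$, by the maximum principle. We call it a \emph{level line}, and we put Lebesgue measure on $s$. An edge $e$ is used by level lines of measure $|du(e)|$. Each current line shares exactly one edge with each level line.

\begin{lemma}
\label{lem:pass}
The following holds for all small enough squares $S$, uniformly in $n$. Suppose that a drawn current line or level line passes through a point $z\in S$ that lies in the range or in a selected quad, but in no selected quad of diameter larger than $r_S$. Then $S$ is admissible. If $S$ is neck-free, the line contains a controlled arc, for the dual network in the case of a level line.
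\end{lemma}

\begin{proof}
A bead between a left and a right bubble is attached to the rest of the network at one vertex, and likewise in the dual network. So our lines enter it only if it contains $x$ or $y$. The chains around a selected quad $Q$ have diameter at most $3\diam Q$, so they contain such a bead for only finitely many $Q$. Even then the bead is at positive distance from $Q$. Hence there is $r_0>0$ such that
\[\dist(z,Q)\ge\min(\theta\diam Q,\,r_0)\]
for every selected $Q$ that does not contain $z$. For small $S$, this gives admissibility by our choice of $\lambda$ and $\CA_3$.

Follow a current line from $z$ in both directions. Both halves cross $\CA_2$, and at most one of them enters the left bubble that crosses $\CA_1$, if there is one. The other half contains a controlled arc.

The same argument applies to a level line, unless both halves enter the crossing right bubble $B$ before leaving $\CB_S(\lambda')$. In that case the cycle consists of an arc in this disk and a crosscut of $B$. By (S1), the crosscut can be redrawn with a diameter that tends to $0$ with $r_S$, uniformly in $B$. For small $S$ the cycle then cannot separate $x$ from $y$.
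\end{proof}

Fix $M$ such that $\max(\Lambda_S,\Lambda_S^*)<M$ with density at least $1-c_0/4$. If $S$ satisfies this bound and $n$ is large, then \eqref{eq:mod} gives
\begin{equation}
\label{eq:two}
\begin{aligned}
\text{mass of current lines with a controlled arc}&\le(M\rho_n\mu_n(S))^{1/2},\\
\text{mass of level lines with a controlled arc}&\le(M\mu_n(S)/\rho_n)^{1/2}.
\end{aligned}
\end{equation}
Below, $C$ denotes a constant that depends only on $M$, $c_0$ and the shapes of our annuli.

\subsection{No energy escapes to small quads}

\begin{proposition}
\label{prop:energy}
We have $\lim_{m\to\infty}\sup_n\mu_n(\{Q_i:i>m\})=0$.
\end{proposition}

\begin{proof}
Fix $\zeta>0$, and choose $m_0$ such that $m_S\le m_0$ with density at least $1-c_0/4$ in Lemma~\ref{lem:porous}. Call $S$ good if it is neck-free, $\max(\Lambda_S,\Lambda_S^*)<M$ and $m_S\le m_0$. Good squares have density at least $c_0/2$. Take $k_0$ and then $J$ large. Call an edge \emph{tiny} if its diameter is less than $2^{-k_0-J}$. In each tiny edge that carries current, choose a point, and draw the lines that use the edge through this point.

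Let $S$ be a good square of generation in $[k_0,k_0+J)$. The $\mu_n$-mass of the tiny edges whose point lies in $S$ is the measure of the pairs (level line, current line) that share one of these edges. By Lemma~\ref{lem:pass}, both lines then contain a controlled arc. We use \eqref{eq:two} for the level lines and Lemma~\ref{lem:porous} for the current lines. For large $n$, this mass is at most
\[(M\mu_n(S))^{1/2}\Big((m_0\,\mu_n'(S))^{1/2}+\zeta\,\mu_n(S)^{1/2}\Big),\]
where $\mu_n'(S)$ is the mass of the edges in $\CA_3$ of diameter at least $r_S/m_0$.

Sum over these squares. Each tiny edge is counted at least $c_0J/2$ times. The sum of $\mu_n(S)$ is at most $CJ$. The sum of $\mu_n'(S)$ is bounded in terms of $m_0$ alone, because an edge contributes to it in only boundedly many generations. By Cauchy-Schwarz,
\[\mu_n(\text{tiny edges})\le C(m_0)J^{-1/2}+C\zeta\]
for all large $n$. We choose $\zeta$ small and then $J$ large.
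\end{proof}

\subsection{The resistances depend only on the range}

\begin{proposition}
\label{prop:limit}
The sequence $\rho_n$ converges almost surely to a limit $\rho^\eps(x,y)\in(0,\infty)$, which is a function of $\CR$.
\end{proposition}

\begin{proof}
Let $\tilde\eta$ be a conditionally independent copy of $\eta$ given $\CR$. The two curves have the same selected quads, the same conductances and the same neck-free squares. We use a tilde for the objects defined from $\tilde\eta$. Draw a level line of $N_n$ and, independently, a current line of $\tilde N_{n'}$. The first separates $x$ from $y$ in the plane and the second joins them, so they intersect.

Fix $\zeta>0$. By Proposition~\ref{prop:energy}, there is $m_1$ such that the quads $Q_i$ with $i>m_1$ have mass at most $\zeta$ for all the measures $\mu_n$ and $\tilde\mu_{n'}$. Choose $k_0$ so large that the annuli $\CA_3$ of generation $k_0$ and beyond are too small to contain any of $Q_1,\dots,Q_{m_1}$. Take $J$ large, and then $m$ such that $\diam Q_m<2^{-k_0-J}$. Let $n,n'$ be large.

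If the lines meet in one of $Q_1,\dots,Q_m$, then both use this edge. This has probability at most
\[\sum_{i\le m}|du(Q_i)||\tilde I(Q_i)|\le(\tilde\rho_{n'}/\rho_n)^{1/2}.\]

Otherwise, they meet at a point $z$ outside these quads. Outside the edges, one line avoids the left bubbles and the other avoids the right bubbles. So $z$ lies in the range or in a smaller selected quad. Call a square good if it is neck-free and both curves satisfy $\max(\Lambda_S,\Lambda_S^*)<M$. The point $z$ lies in at least $c_0J/2$ good squares of generation in $[k_0,k_0+J)$. For each of them, both lines contain a controlled arc, by Lemma~\ref{lem:pass}. By independence and \eqref{eq:two}, the probability of this second case is at most
\[\frac{2}{c_0J}\sum_SM\big(\mu_n(S)\,\tilde\mu_{n'}(S)\big)^{1/2}(\tilde\rho_{n'}/\rho_n)^{1/2}\le C\zeta\,(\tilde\rho_{n'}/\rho_n)^{1/2}.\]

The two probabilities add up to at least $1$. Hence $\rho_n\le(1+C\zeta)^2\tilde\rho_{n'}$ for all large $n$ and $n'$. The same holds with the two curves exchanged. The two sequences therefore converge to a common limit in $(0,\infty)$. A common value for two conditionally independent copies is a function of $\CR$.
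\end{proof}

\subsection{Conclusion}

Potential differences are linear combinations of effective resistances. By Proposition~\ref{prop:limit}, the current through each $Q_i$ therefore converges to a function of $\CR$. By Kirchhoff's formula, this current is the conditional expectation given $\CG_n$ of the signed crossing of $Q_i$ by the path of $\CT$ from $x$ to $y$. Its limit is thus $I_{xy}(Q_i)$, and Proposition~\ref{prop:energy} gives
\begin{equation}
\label{eq:sum}
\rho^\eps(x,y)=\sum_iI_{xy}(Q_i)^2/c(Q_i).
\end{equation}

Say that a quad $Q$ is \emph{compatible} with $\eps$ if none of its sides is contained in a selected quad. Every quad is compatible with all small $\eps$. By Lemma~\ref{lem:laminar}, each selected quad is then contained in $Q$ or disjoint from it. Let $C_n(Q)$ be the effective conductance, between the left sides $A,A'$ of $Q$, of the part of $N_n$ inside $Q$.

\begin{lemma}
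\label{lem:Cc}
If $Q$ is compatible with $\eps$, then $C_n(Q)\to c(Q)$.
\end{lemma}

\begin{proof}
For the unit current from $A$ to $A'$, the energy inside $Q$ is $C_n(Q)\rho_n(A,A')^2$. By Proposition~\ref{prop:energy} and the convergence of the currents, it converges to a function of $\CR$. So $C_n(Q)$ converges to a function $C(Q)$ of $\CR$.

By \eqref{eq:dense} and its analog for the right tree, $Q$ has a partner $Q'$ that is selected. Condition on $\CR$ and on the arcs outside $Q\cup Q'$, on the event that these quads are partners. By Proposition~\ref{prop:gibbs}, $Q$ is open with probability $c(Q)/(c(Q)+c(Q'))$. If we also condition on $\CG_n$, this probability becomes $C_n(Q)/(C_n(Q)+c(Q'))$. Bounded convergence gives $C(Q)=c(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Let $Q$ be compatible with $\eps$ and contain neither $x$ nor $y$. By Lemma~\ref{lem:Cc}, the total current through $Q$ converges to a function of $\CR$. This limit is $I_{xy}(Q)$, again by Kirchhoff's formula. The energy inside $Q$ therefore converges to $I_{xy}(Q)^2/c(Q)$. By Proposition~\ref{prop:energy},
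\begin{equation}
\label{eq:refine}
I_{xy}(Q)^2/c(Q)=\sum_{Q_i\subset Q}I_{xy}(Q_i)^2/c(Q_i).
\end{equation}

If $\eps'<\eps$, then each quad selected for $\eps'$ lies in one selected for $\eps$, and the latter is compatible with $\eps'$. By \eqref{eq:sum} and \eqref{eq:refine}, $\rho^{\eps'}(x,y)=\rho^\eps(x,y)$. We denote the common value by $\rho(x,y)$. It is defined for all $x,y$, since we can take $\eps$ small. Applying \eqref{eq:refine} to any finite disjoint family, and using \eqref{eq:sum}, gives \eqref{eq:rho}.

Given disjoint quads, take $\eps$ compatible with all of them. In $N_n$, replace the part inside each quad by a single edge of conductance $C_n(Q)$. This changes neither the joint law of their states nor the resistances between their sides. The transfer current theorem gives \eqref{eq:det} conditionally on $\CG_n$, with $C_n$ and $\rho_n$ in place of $c$ and $\rho$. We let $n\to\infty$ and take the conditional expectation given $\CR$.
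\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $W_0\subset W$ be finite sets of left bubbles in the bead, or equal to $\partial$. Take $\eps$ so small that none of them is contained in a selected quad. For large $n$, they belong to distinct vertices of $N_n$. The conductances of the network on $W$ with effective resistances $\rho_n$ are bounded by the numbers $1/\rho_n$. Every subsequential limit of these networks has effective resistances $\rho$. So $\rho$ is a resistance metric, and the networks converge.

Let $\sigma$ be a shape on $W_0$ with all its vertices in $W$. Apply Lemma~\ref{lem:trace} to $N_n$, let $n\to\infty$, and condition on $\CR$. We get
\[\p[\CT\text{ has shape }\sigma\mid\CR]\le\p[T_W\text{ has shape }\sigma\mid\CR].\]
The total variation distance between the two laws is therefore at most the conditional probability that the subtree of $\CT$ spanned by $W_0$ has a branch point outside $W$. All branch points of $\CT$ are in $\CV$, so this tends to $0$ as $W$ grows.

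This proves the theorem in the outer beads whose closure lies in $\D$. By (S3), it is a statement about the conformally invariant law of the curve in one bead. So it transfers by conformal maps to every outer bead. Finally, for $x$ and $y$ in different outer beads, we set $\rho(x,y)=\rho(x,\partial)+\rho(\partial,y)$. The networks are then joined at the single vertex $\partial$, and their spanning trees are independent. So are the pieces of $\eta$ given $\CR$.
\end{proof}

\section{Comments}

\subsection{Correlations}

Formula \eqref{eq:det} shows that, given the range, the states of disjoint quads are negatively correlated. The covariance of two of them is $-c(Q_1)c(Q_2)G_{12}^2$. For one quad it reads $\p[Q\text{ is open}\mid\CR]=c(Q)\rho(A,A')$, which is Kirchhoff's formula in the continuum.

\subsection{Questions that remain}

We have not shown that the labels are a function of the range when $\kappa>\kappa_0$. We have also not treated lattice models. The analogy of Section~2.1 suggests that the effective resistances between the large left faces of a critical FK interface converge to $\rho$, with no rescaling.

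It is also shown in \cite{MSW} that the loops of $\CLE_\kappa$ are not determined by the gasket. In that problem the number of loops can change, so the discrete conditional law is not a spanning tree. Our argument relies on electrical networks and does not apply to it.

\appendix

\section{Eliminating vertices}
\label{app}

We prove Lemma~\ref{lem:trace}. For a single path it follows from Cao's theorem on partial loop erasure \cite{Cao}. The argument below treats all the branches at once.

It is enough to eliminate one vertex $v$ that is not a vertex of $\sigma$. We may assume that the network has no multiple edges and no self-loops. Let $c_v$ be the total conductance at $v$. The new network keeps the edges away from $v$, and has a new edge of conductance $c(av)c(vb)/c_v$ between any two neighbors $a,b$ of $v$. We keep the new edges distinct from the old ones.

For a nonempty set of vertices $X$, let $D(X)$ be the determinant of the Laplacian with the rows and columns of $X$ removed. Let $Z$ be the total weight of the spanning trees, and let $w(\cdot)$ denote the product of conductances. Then $T$ contains a given subtree $\tau$ with probability $w(\tau)D(\tau)/Z$. Primes refer to the new network. By the Schur complement formula, $Z'=Z/c_v$, and $D'(X)=D(X)/c_v$ when $v\notin X$.

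The tree $T$ has shape $\sigma$ if and only if it contains a subdivision $\tau$ of $\sigma$, which is then unique. If $v\notin\tau$, then $\tau$ has the same probability in the two networks.

Otherwise $v$ has two neighbors $a,b$ in $\tau$. Put $X=\tau\setminus\{v\}$. Expanding $D(X)$ according to the cycle of the permutation that contains $v$ gives
\[D(X\cup\{v\})=D'(X)+\sum_\gamma\frac{w(\gamma)}{c_v}\,D(X\cup\gamma).\]
Here $\gamma$ ranges over the oriented simple cycles through $v$ that avoid $X$, including those of length two. Iterating,
\[D(X\cup\{v\})=\sum_{k\ge0}\ \sum_{\gamma_1,\dots,\gamma_k}\ \prod_{i=1}^k\frac{w(\gamma_i)}{c_v}\;D'\big(X\cup(\gamma_1\cup\dots\cup\gamma_k)\setminus\{v\}\big),\]
where the cycles avoid $X$ and meet each other only at $v$.

To each term, associate the subtree $\tau'$ of the new network in which the path $a,v,b$ is replaced by the path that starts at $a$, runs through $\gamma_1\setminus\{v\},\dots,\gamma_k\setminus\{v\}$ and ends at $b$. It uses $k+1$ new edges. Multiplying the identity by $w(\tau)/Z$ shows that the probability of $\tau$ is the sum of the probabilities of these subtrees $\tau'$.

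Each $\tau'$ is a subdivision of $\sigma$. It determines $\tau$, which is recovered by replacing the part from its first to its last new edge by a visit to $v$. Summing over $\tau$ proves the lemma. \qed

\end{document}
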